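# Crystallization in three dimensions for pair potentials of Lennard-Jones type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove crystallization in $\mathbb R^3$, among all point configurations, for pair potentials with a narrow well. The ground state is a relaxed hexagonal close packing for all Lennard-Jones potentials with large exponents, for stiff Morse potentials, and for the 12–6 Kihara potential with a large core. We also remove the three-body term from the fcc theorem of Flatley and Theil, which they left as an open problem.

## 1. Introduction

For a finite set $X\subset\mathbb R^3$ let
$$E(X)=\sum_{\{x,y\}\subset X}V(|x-y|),\qquad E_N=\inf_{\#X=N}E(X).$$
The crystallization conjecture [BL] predicts that minimizers become periodic as $N\to\infty$.

### Known results

Crystallization is known for the Lennard-Jones potential on the line [GR], and for sticky disks [HR] and narrow wells [T] in the plane. For completely monotone repulsions at fixed density, optimal lattices are known in dimensions 8 and 24 [CKMRV] and, by a recent preprint, in dimension 2 [O].

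In dimension three, the best result for localized interactions is due to Flatley and Theil [FT]. They prove face-centred cubic (fcc) crystallization for a narrow pair well **plus a three-body potential**. They state the removal of that term as an open problem [FT, §2.1].

The other three-dimensional results are of a different kind. Sütő's delocalized potentials [S] have highly degenerate ground states. Luo and Wei [LW] minimize the Lennard-Jones energy among Bravais lattices, a class that excludes the hexagonal close packing (hcp). The papers [BP, LA, RCTS] compare close-packed stackings with each other.

To my knowledge, no Lennard-Jones, Morse or Kihara potential was known to crystallize in $\mathbb R^3$.

### New results

Two sets are *$\eta$-close on a ball* if every point of either set in that ball is within $\eta$ of the other set.

Let $L\ni0$ be a periodic set whose symmetry group is transitive on $L$, and put $e_*=\frac12\sum_{k\in L\setminus0}V(|k|)$. Call $x\in X$ *$(r,\eta)$-perfect* if $X\cap B(x,r)$ is $\frac12$-separated and $X$ is $\eta$-close on $B(x,r)$ to $x+QL$ for some $Q\in O(3)$.

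**Definition.** $V$ *crystallizes into* $L$ if the following hold.

* **(a)** There are $c_1,c_2>0$ with $c_1N^{2/3}\le E_N-e_*N\le c_2N^{2/3}$ for all $N$.
* **(b)** For all $r,\eta>0$ there is $c_3$ such that every finite $X$ has at most $c_3\,(E(X)-e_*\#X)$ atoms that are not $(r,\eta)$-perfect.
* **(c)** Every periodic configuration has energy per particle at least $e_*$, with equality only for congruent copies of $L$.

By (a) and (b), all but $O(N^{2/3})$ atoms of a minimizer are $(r,\eta)$-perfect. Hence suitable translates of minimizers converge locally, along a subsequence, to a copy of $L$. This is the formulation of the conjecture in [BL, §2.1].

Let $T=\mathbb Z(1,0)+\mathbb Z(\frac12,\frac{\sqrt3}2)$, $v=(\frac12,\frac{\sqrt3}6)$ and $h=\sqrt{2/3}$. A *Barlow packing* is a congruent copy of
$$\bigcup_{j\in\mathbb Z}(T+n_jv)\times\{jh\},\qquad n_j\in\mathbb Z,\quad n_{j+1}-n_j=\pm1 .$$
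The choice $n_j=j$ gives fcc, and $n_j=j\bmod2$ gives hcp. A *relaxed hcp* is the image of hcp under a matrix $\operatorname{diag}(a,a,a')$ with $a,a'>0$.

**Theorem 1.** *Each of the following potentials crystallizes into a relaxed hcp:*

1. *the Lennard-Jones potential $\dfrac{m\,r^{-n}-n\,r^{-m}}{n-m}$, for all $n>m\ge m_0$, where $m_0$ is an absolute constant;*
2. *the Morse potential $e^{-2a(r-1)}-2e^{-a(r-1)}$, for all sufficiently large $a$;*
3. *the Kihara potential, equal to $\big(\frac{1-a}{r-a}\big)^{12}-2\big(\frac{1-a}{r-a}\big)^{6}$ for $r>a$ and to $+\infty$ otherwise, for all $a<1$ sufficiently close to $1$.*

*Moreover, for small $\alpha$, every $\alpha$-localized pair potential of Flatley and Theil (recalled in §7) crystallizes into fcc, with no three-body term.*

Theorem 1 follows from a general criterion. Define
$$\|V\|_a=\sup_{r\ge a}r^6\big(|V|+r|V'|+r^2|V''|\big).$$
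The layer couplings, familiar from the study of polytypes [LA], are
$$J_j=\sum_{t\in T}\big[V(|(t,jh)|)-V(|(t+v,jh)|)\big]\qquad(j\ge2).$$
Put
$$\gamma=|J_2|-\sum_{j\ge3}(j-1)|J_j|.$$

**Theorem 2.** *For every $K\ge1$ there is $\varepsilon>0$ with the following property. Let $V:(0,\infty)\to(-\infty,+\infty]$ be continuous and twice differentiable on $[\frac43,\infty)$, with $\min V=V(1)=-1$. Let $0<\delta\le\varepsilon$ and put*
$$\tau=\|V\|_{4/3},\qquad \tau'=\|V\|_2,\qquad\omega=\min(\tau,\delta).$$
*Assume:*

* **(H1)** *$V\ge1/\varepsilon$ on $(0,1-\delta]$, $V\ge-\varepsilon$ on $[1+\delta,\infty)$, and $\tau\le\varepsilon$.*
* **(H2)** *$\{V<-\frac14\}$ is an interval. On it, $V$ is twice differentiable and $V''\ge\frac12$ wherever $|V'|\le2$.*
* **(H3)** *$\gamma>0$, $\tau'\le K\gamma$ and $\tau\omega\le\varepsilon\gamma$.*

*Then $V$ crystallizes into a dilated fcc if $J_2>0$, and into a relaxed hcp if $J_2<0$.*

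The thresholds come from a compactness argument and are not explicit. The classical potential $r^{-12}-2r^{-6}$ is not covered.

### Method and external inputs

The starting point is an idea of Schäffner and Schlömerkemper [SS] for chains. They give each longer-range interaction a share of the nearest-neighbour interaction, chosen so that each resulting subsystem is in equilibrium. The shares sum to one because the lattice spacing is stationary.

Lemma 5 below is a three-dimensional version. The shares now come from the rigidity of tetrahedra and octahedra. They add up correctly because fcc and hcp have exactly as many symmetry classes of bonds as lattice parameters. The shares can have either sign, so we distribute only the linear part of the bond energy and keep its convexity to absorb errors.

We use two major theorems. The use of the second to control long bonds goes back to [T, FT].

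**Theorem H** (Hales [H], computer-assisted). *A nonempty $1$-separated subset of $\mathbb R^3$ in which every point has twelve others at distance $1$ is a Barlow packing.*

We also use the classical fact that thirteen such neighbours are impossible.

**Theorem FJM** [FJM]. *There is $C$ such that, for every ball $B\subset\mathbb R^3$ and every $u\in H^1(B;\mathbb R^3)$, some $Q\in SO(3)$ satisfies*
$$\int_B|\nabla u-Q|^2\le C\int_B\operatorname{dist}^2(\nabla u,SO(3)).$$

**Constants.** $C$ denotes absolute constants. Given $K$, we choose $R\ge1000$ large, then $\eta$ small depending only on $R$, and finally $\varepsilon$ small. Constants $C_R$ depend only on $R$. In §§2–6, $V$ satisfies the hypotheses of Theorem 2.

## 2. The reference crystal

We recall some elementary facts about Barlow packings.

* Each site has twelve neighbours at distance 1. These pairs are the *bonds*. All other distances lie in $\mathcal S=\{\sqrt{i/3}:i\in\mathbb Z,\ i\ge6\}$.
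* Layer $j$ and its sites have *hexagonal type* if $n_{j-1}=n_{j+1}$, and *cubic type* otherwise. A site is hexagonal exactly when two of its neighbours are at distance $2h$. The segment joining these two is perpendicular to the layers.
* The bonds are the edges of a face-to-face tiling by regular tetrahedra and octahedra, called *cells*. Every point of space is within $1/\sqrt2$ of a site.

We interpolate maps defined on sites piecewise affinely. For this, each octahedron is cut into eight simplices at its centre, where the map is assigned the mean of its six vertex values. This interpolation reproduces affine maps and commutes with symmetries.

If $J_2>0$, let $L_0=\mathrm{fcc}$, $q=1$ and $A_\ell=\ell_1I$. If $J_2<0$, let $L_0=\mathrm{hcp}$, $q=2$ and
$$A_\ell=\operatorname{diag}\Big(\ell_1,\ \ell_1,\ h^{-1}\sqrt{\ell_2^2-\ell_1^2/3}\Big).$$
The symmetry group $G$ of $L_0$ is transitive on sites and has $q$ orbits of bonds. For hcp these are the bonds within layers and the bonds between layers. In $A_\ell L_0$, bonds of class $i$ have length $\ell_i$.

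The linear parts of $G$ commute with $A_\ell$, so $G$ also acts on $A_\ell L_0$ by isometries. A copy of $L_0$ is determined by one site and its twelve neighbours.

**Lemma 3.** *Let $\ell$ minimize $e(\ell)=\frac12\sum_{k\in L_0\setminus0}V(|A_\ell k|)$ over $[1-\delta,1+\delta]^q$. Then $\ell$ is an interior point, $\nabla e(\ell)=0$, and*
$$|V'(\ell_i)|\le C\tau,\qquad|\ell_i-1|\le C\omega,\qquad0\le V(\ell_i)+1\le C\tau\omega.\tag{1}$$
*Moreover, for $|r-1|<\delta$,*
$$V(r)\ge V(\ell_i)+V'(\ell_i)(r-\ell_i)+\tfrac14(r-\ell_i)^2.\tag{2}$$

*Proof.* Write $e(\ell)=\frac6q\sum_iV(\ell_i)+g(\ell)$, where $|g|+|\nabla g|\le C\tau$. Comparison with $(1,\dots,1)$ gives $V(\ell_i)\le-\frac12$. So $\ell$ is interior by (H1). Hence $\nabla e(\ell)=0$ and $|V'(\ell_i)|\le C\tau\le1$.

On the interval $\{V<-\frac14\}$ consider
$$H(r)=V'(r)-V'(\ell_i)-\tfrac12(r-\ell_i).$$
It vanishes at $\ell_i$, and (H2) gives $H'\ge0$ wherever $|H|\le\frac12$. Thus $H\ge0$ to the right of $\ell_i$ and $H\le0$ to the left. Integration gives (2) on this interval. Outside it, (2) holds because its right side is at most $-\frac14$.

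Taking $r=1$ in (2) gives
$$V(\ell_i)+1+\tfrac14(\ell_i-1)^2\le C\tau|\ell_i-1|.$$
Together with $|\ell_i-1|\le\delta$, this proves (1). ∎

From now on $A=A_\ell$, $L=AL_0$ and $e_*=e(\ell)\le-5$. Bonds and cells of $L$ are the images of those of $L_0$. A pair of distinct sites that is not a bond is called *long*.

## 3. Rigidity and the splitting of bond forces

The linearized elongation of a pair $(p,p')$ under a displacement $w$ is
$$\lambda_{p,p'}(w)=\frac{p'-p}{|p'-p|}\cdot\big(w(p')-w(p)\big).$$
We will use the elementary inequality
$$0\le|a+z|-|a|-\frac{a\cdot z}{|a|}\le\frac{|z|^2}{2|a|}\qquad(a\ne0).\tag{3}$$

Each cell is infinitesimally rigid: if $\lambda_b(w)=0$ for all its edges $b$, then $w$ is an infinitesimal rigid motion on its vertices. This is the classical Cauchy–Dehn theorem for convex polyhedra with triangular faces. It is a maximal-rank condition, so the resulting linear estimates are uniform under small deformations.

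**Lemma 4.** *For each $r\ge1$ there are $\eta_r,C_r>0$ with the following property. Take the cells of a Barlow packing that meet the open ball of radius $r$ about a site, and apply a linear map within $\eta_r$ of $I$. If a map $u$ on their vertices is within $\eta_r$ of an isometry, then it is within*
$$C_r\max_b\big||u(b)|-|b|\big|$$
*of an isometry. Here $b$ ranges over the edges, and $|b|$ denotes length.*

*Proof.* The cells are connected through triangular faces, and infinitesimal rigid motions that agree on a triangle are equal. So the whole framework is infinitesimally rigid. Before deformation there are finitely many such frameworks up to congruence.

Compose $u$ with an isometry so that its least-squares closest isometry is the identity. Then $w=u-\mathrm{id}$ is orthogonal to the infinitesimal rigid motions. By (3),
$$\|w\|\le C_r\max_b|\lambda_b(w)|\le C_r\max_b\big||u(b)|-|b|\big|+C_r\|w\|^2.$$
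The last term can be absorbed when $\eta_r$ is small. ∎

**Lemma 5 (splitting).** *There are $G$-invariant coefficients $c(p,p';b)$, indexed by ordered long pairs and bonds of $L$, with the following properties. They satisfy $|c|\le C$ and vanish unless $b$ lies in the $2$-neighbourhood of the segment $[p,p']$. Furthermore,*
$$\lambda_{p,p'}=\sum_bc(p,p';b)\,\lambda_b,\tag{4}$$
*and, for every bond $b$,*
$$V'(|b|)+\frac12\sum_{(p,p')\text{ long}}V'(|p-p'|)\,c(p,p';b)=0,\tag{5}$$
$$\sum_{|p-p'|\ge t}|p-p'|^{-7}\,|c(p,p';b)|\le Ct^{-3}\qquad(t\ge1).\tag{6}$$

*Proof.* Let $\nu$ be the unit direction of $p'-p$. After interpolating $w$,
$$\lambda_{p,p'}(w)=\int_{[p,p']}\nu\cdot\partial_\nu w.$$
Divide the segment among the cells it meets. The contribution of one cell is a bounded linear functional of $w$ at its vertices, and it vanishes on infinitesimal rigid motions. It is therefore a combination of the $\lambda_b$ of that cell with bounded coefficients. This gives (4).

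To obtain invariance, choose coefficients for one pair in each $G$-orbit, average over its finite stabilizer, and transport them by $G$.

For fixed $b$, at most $Ct^4$ pairs of length in $[t,2t]$ have $c\ne0$. Indeed, there are at most $Ct^3$ difference vectors and at most $Ct$ starting points for each. Dyadic summation gives (6), so the sum in (5) converges absolutely.

By invariance, the left side of (5) is a number $f_i$ depending only on the class $i$ of $b$. Apply (4) to $w(Ak)=(\partial_{\ell_i}A_\ell)k$. For this displacement, $\lambda_b(w)$ equals 1 on class $i$ and 0 on any other class. Hence
$$\sum_{b\text{ of class }i}c(p,p';b)=\partial_{\ell_i}|p-p'|.$$
Sum the left side of (5) over the bonds of class $i$ in one period, and exchange the sums using periodicity. Dividing by the number of sites per period gives
$$\frac6qf_i=\frac6qV'(\ell_i)+\frac12\sum_{(0,k)\text{ long}}V'(|k|)\,\partial_{\ell_i}|k|=\partial_{\ell_i}e(\ell)=0.\qquad∎$$

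## 4. Geometry of an arbitrary configuration

The first lemma follows the minimal-distance argument of [T, FT].

**Lemma 6.** *Every finite $X$ has a subset $X'$, all of whose distances exceed $1-\delta$, such that*
$$E(X)-e_*\#X\ge E(X')-e_*\#X'+\#(X\setminus X').$$

*Proof.* Let $X'$ minimize $E$ among subsets of $X$. The inequality follows from $e_*\le-1$.

Let $\mu$ be the largest number of points of $X'$ in a closed ball of radius $\frac14$. Since $V(r)\ge-C(1+r)^{-6}$, the negative interactions of any atom sum to at least $-C\mu$. Deleting the atoms in a fullest ball changes the energy by at most
$$-\frac{\mu(\mu-1)}{2\varepsilon}+C\mu^2.$$
Minimality forces $\mu\le1$. If a distance were at most $1-\delta$, deleting one endpoint would now change the energy by at most $-1/\varepsilon+C<0$. ∎

Until the end of §5, $X$ is finite and nonempty, has finite energy, and has all distances greater than $1-\delta$. A *bond* of $X$ is a pair at distance less than $1+\delta$.

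### Regular atoms

For small $\varepsilon$, every atom has at most twelve bonds. Otherwise a limit $\delta\to0$ would give thirteen kissing neighbours.

There is also $R_1\ge20R$, depending only on $R$ and $\eta$, such that the following holds for small $\varepsilon$:

> If all atoms in $B(x,R_1)$ have twelve bonds, where $x\in X$, then $X$ is $\eta$-close on $B(x,20R)$ to a Barlow packing $P_x\ni x$.

Indeed, take counterexamples centred at $0$ with $R_1\to\infty$ and $\delta\to0$. A subsequence converges locally to a set satisfying the hypothesis of Theorem H, which is a contradiction.

Call $x$ *regular* if all atoms in $B(x,R_1)$ have twelve bonds, and fix $P_x$ for each such $x$. On $B(x,10R)$, atoms are matched one-to-one with nearby sites of $P_x$. The twelve bonds of an atom must go to the twelve bonds of its site, so the matching preserves bonds in both directions.

Since $\eta$ is small, distances between these sites are recovered by rounding the distances between atoms to $\{1\}\cup\mathcal S$. In particular, the type of an atom does not depend on which packing is used.

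A regular atom is *faulted* if its type differs from that of the sites of $L_0$. An atom is *bad* if it is irregular or faulted. Let $N_I$, $N_F$ and $N_B=N_I+N_F$ count irregular, faulted and bad atoms. Let $N_D$ count atoms with fewer than twelve bonds. Then
$$N_I\le C_RN_D.\tag{7}$$

Let $M=\bigcup_{x\in X}\overline B(x,1)$. If $x$ is regular, then $B(x,2)\subset M$. So $\partial M$ lies on the unit spheres about irregular atoms. Using the isoperimetric inequality, we get
$$\operatorname{Per}(M)\le4\pi N_I,\qquad(\#X)^{2/3}\le CN_I.\tag{8}$$

Let $d(x)$ be the distance from $x$ to the set of bad atoms. For $t\ge1$,
$$\#\{x\in X:d(x)\le t\}\le Ct^3N_B.\tag{9}$$

### Charts

**Lemma 7.** *For each atom $x$ with $d=d(x)\ge1000$ there is a map $\Psi_x$ on $\Omega_x=B(x,d/2)$, with $\Psi_x(x)=0$, such that:*

1. *$\Psi_x$ is $1.1$-bi-Lipschitz, its image contains $B(0,0.45d)$, and $\Psi_x^{-1}(L)=X\cap\Omega_x$. Bonds correspond to bonds.*
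2. *Put $u_x=\Psi_x^{-1}$. On each ball $B(k,5)$ with $k\in L\cap B(0,0.4d)$, the map $u_x$ is the interpolant of its values on $L$ and is within $C\eta$ of an isometry in $W^{1,\infty}$.*
3. *On $\Omega_x\cap\Omega_{x'}$ we have $\Psi_{x'}=g\circ\Psi_x$ for some $g\in G$.*

*Proof. Local charts.* Let $y$ be an atom with $d(y)\ge100$. All layers of $P_y$ whose planes meet $B(y,90)$ have the type of $L_0$. So $P_y=\iota(L_0)$ on that ball, for an isometry $\iota$ with $\iota(0)=y$.

For $k\in L_0\cap B(0,80)$, let $\phi_y(Ak)$ be the atom matched to $\iota(k)$, and interpolate. On $B(0,70)$, the map $\phi_y-\iota$ and its gradient are $O(\eta)$. Hence $\phi_y$ is a $1.1$-bi-Lipschitz embedding there, and $\phi_y(B(0,15))\supset B(y,10)$. Let $\psi_y$ be its inverse on $B(y,10)$.

Suppose that the domains of $\psi_y$ and $\psi_{y'}$ meet. On $L_0\cap B(0,20)$, the map $A^{-1}\phi_{y'}^{-1}\phi_yA$ takes values in $L_0$ and changes distances by at most $4\eta$. It therefore preserves them exactly and extends to an isometry. This isometry maps a site and its neighbours into $L_0$, so it is some $g\in G$. Interpolation commutes with $G$, so $\psi_{y'}=g\circ\psi_y$ on the overlap.

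*Continuation.* Put $D=d-110\ge0.89d$. The ball $B(x,D)$ contains $x$ and misses $\partial M$, so it lies in $M$. It is therefore covered by domains of local charts.

The germs of the maps $g\circ\psi_y$ form a covering space of this ball, and $G$ acts simply transitively on its fibres. The ball is simply connected. Thus $\psi_x$ continues to a map $\Psi$ on $B(x,D)$ that has the form $g\circ\psi_y$ on the part of each chart domain in the ball. Two such maps on a connected open set differ by one element of $G$. This gives (3) of the lemma.

*Injectivity.* We use John's lifting argument [J]. The map $\Psi$ is a local homeomorphism and is locally $1.1$-bi-Lipschitz. Every segment from $0$ of length less than $D/1.1$ lifts to a path from $x$, because partial lifts stay in a compact subset of $B(x,D)$. These lifts define a continuous right inverse $u$ on $B(0,D/1.1)$.

Both $u$ and $\Psi$ are $1.1$-Lipschitz, since their domains are convex. On $B(x,D/1.21)$, the set where $u\circ\Psi=\mathrm{id}$ is nonempty, open and closed, so it is the whole ball. Restricting $\Psi$ to $\Omega_x$ gives the first two assertions. ∎

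For a bond $b$ of $X$ contained in some $\Omega_x$, put $\ell(b)=|\Psi_x(b)|$. This does not depend on $x$. For all other bonds put $\ell(b)=\ell_1$. Define
$$\sigma_b=|b|-\ell(b),\qquad S=\sum_b\sigma_b^2,\qquad S(x,r)=\sum_{b\subset B(x,r)}\sigma_b^2 .$$
Note that $|\sigma_b|\le2\delta$.

**Lemma 8.** *Let $d(x)\ge1000$ and $\frac43\le r\le d(x)/30$. There is $Q\in O(3)$ such that*
$$|u_x(p)-x-Qp|^2\le Cr\,S(x,9r)\qquad(|p|\le r).\tag{10}$$
*If $k\in L$ and $|k|=r$, then*
$$\Big||u_x(k)-x|-r-\sum_bc(0,k;b)\,\sigma_{u_x(b)}\Big|\le C\,S(x,9r).\tag{11}$$

*Proof.* Let $B=B(0,3r)$. For each cell meeting $B$, apply Lemma 4 with radius 3 at one of its vertices. The bonds involved lie in $B(0,8r)$, so their images lie in $B(x,9r)$. Summing over cells gives
$$\int_B\operatorname{dist}^2(\nabla u_x,O(3))\le C\,S(x,9r).$$
By Lemma 7(2), $\det\nabla u_x$ has constant sign on $B$. Theorem FJM therefore gives $Q\in O(3)$ such that $w(p)=Q^T(u_x(p)-x)-p$ satisfies
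$$\int_B|\nabla w|^2\le C\,S(x,9r).$$

The gradient of $w$ is constant on simplices of bounded diameter and of volume bounded below. Cauchy–Schwarz along $[0,p]$ thus gives $|w(p)|^2\le Cr\int_B|\nabla w|^2$, which is (10).

By (3) and (10), $|u_x(k)-x|-r$ differs from $\lambda_{0,k}(w)$ by at most $C\,S(x,9r)$. Also by (3), $|\sigma_{u_x(b)}-\lambda_b(w)|$ is at most $C\int|\nabla w|^2$ over any cell containing $b$. In the construction of Lemma 5, each bond with $c(0,k;b)\neq0$ is an edge of a cell meeting $[0,k]$, and such cells lie in $B$. Now (4) gives (11). ∎

## 5. The energy estimate

Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Put
$$\rho(x)=\max\big(R,\,d(x)/100\big),\qquad V_x(r)=V(r)\,\chi(r/\rho(x)).$$
Then $\|V_x\|_a\le C\|V\|_a$ for $a\ge\frac43$. Let $[r]$ be a nearest element of $\mathcal S$ to $r$, and define
$$V_0(r)=\begin{cases}-1,&r<1+\delta,\\ V(r),&1+\delta\le r<\frac43,\\ V([r])\,\chi([r]/R),&r\ge\frac43.\end{cases}$$
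This function vanishes for $r\ge2R+1$. By (1), $V_0(|Ak|)=V_0(|k|)$ for all $k\in L_0\setminus0$.

For a function $f$ write
$$\mathcal E_x(f)=\frac12\sum_{y\in X\setminus x}f(|x-y|)-\frac12\sum_{k\in L\setminus0}f(|k|).$$
Then
$$E(X)-e_*\#X=\sum_x\big[\mathcal E_x(V_0)+\mathcal E_x(V_x-V_0)+\mathcal E_x(V-V_x)\big].\tag{12}$$
We estimate the three sums in turn.

### Defects and stacking faults

**Lemma 9.** $\displaystyle\sum_x\mathcal E_x(V_0)\ge\tfrac12N_D+\tfrac12\gamma N_F-C_R\,\varepsilon N_I$.

*Proof.* An irregular atom with $j$ bonds contributes at least $\frac12(12-j)-C_R\varepsilon$. So the irregular atoms contribute at least $\frac12N_D-C_R\varepsilon N_I$.

Let $\tilde J_j$ and $\tilde\gamma$ be the quantities $J_j$ and $\gamma$ for $V\chi(\cdot/R)$. For $R$ large,
$$\sum_jj\,|J_j-\tilde J_j|\le C\tau'\sum_jj\max(R,j)^{-4}\le CK\gamma R^{-2}\le\gamma/2.$$
Thus $\tilde\gamma\ge\gamma/2$, and $\tilde J_2$ has the sign of $J_2$.

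Let $x$ be regular. Then $\mathcal E_x(V_0)$ can be computed exactly in $P_x$. Number the layers so that $x$ is in layer 0. Put $a_j=1$ if $n_j\equiv n_0\pmod3$, and $a_j=0$ otherwise. Let $a_j^0$ be the corresponding number for $L_0$. Since $3v\in T$ and $T-v=-(T+v)$,
$$2\mathcal E_x(V_0)=\sum_{|j|\ge2}\tilde J_{|j|}\,(a_j-a_j^0).$$

Call a layer *wrong* if its type differs from that of $L_0$. By the choice of $L_0$, the term $j=\pm2$ equals $|\tilde J_2|$ if layer $\pm1$ is wrong, and 0 otherwise. Any other term vanishes unless a layer strictly between $0$ and $j$ is wrong.

Let $w_i(x)\in\{0,1,2\}$ count the wrong layers among $\pm i$. We obtain
$$2\mathcal E_x(V_0)\ge\sum_{i\ge1}\kappa_iw_i(x),\qquad\kappa_i=|\tilde J_2|\,\mathbf 1_{i=1}-\sum_{j\ge\max(3,i+1)}|\tilde J_j|.$$
Here $\sum_i\kappa_i=\tilde\gamma$, $|\kappa_i|\le C\tau$, and $\kappa_i=0$ for $i\ge3R$. It remains to prove that
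$$\Big|\sum_{x\text{ regular}}w_i(x)-2N_F\Big|\le C_RN_I\qquad(1\le i<3R).\tag{13}$$

Count chains of bonds $z_0,\dots,z_i$ that have a regular end $z$ such that, in $P_z$, the atom $z_0$ is hexagonal and each $z_j$ lies $j$ layers from $z_0$. If both ends are regular, the condition is the same at either end. Indeed, rounding distances shows that the chain and the neighbours of $z_0$ have congruent images in the two packings, and the neighbours of a hexagonal site determine the direction of the layers.

Each regular hexagonal atom starts $2\cdot3^i$ such chains. Each regular $x$ ends $3^it_i(x)$ of them, where $t_i(x)$ counts the hexagonal layers among $\pm i$. At most $C_RN_I$ chains have an irregular end. Hence $\sum_{x\text{ regular}}t_i(x)$ is twice the number of regular hexagonal atoms, up to an error $C_RN_I$.

For fcc we have $w_i=t_i$, and for hcp we have $w_i=2-t_i$. In both cases (13) follows. ∎

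### Elastic energy

**Lemma 10.** $\displaystyle\sum_x\mathcal E_x(V_x-V_0)\ge\tfrac18S-(C_R\tau\omega+C\tau'^2)N_B-C_R\tau N_I$.

*Proof.* Write $U_x=V_x-V_0$. Call $x$ *deep* if $d(x)\ge100R$, and *shallow* otherwise. Put
$$\beta_x=\frac12\sum_{b\ni x}\Big[V'(\ell(b))\,\sigma_b+\tfrac14\sigma_b^2\Big].$$

*Step 1: shallow atoms.* There are at most $C_RN_B$ of these, and they have $\rho(x)=R$. On bonds $U_x=V+1$. By (1) and (2), the bonds at $x$ contribute at least $\beta_x$.

The function $U_x$ vanishes on $[1+\delta,\frac43)$ and beyond $2R+1$. For $r\ge\frac43$ it satisfies $|U_x(r)|\le C\tau|r-[r]|$. By (1), the sum over $L$ in $\mathcal E_x(U_x)$ is at most $C_R\tau\omega$.

If $x$ is irregular, its non-bond terms sum to at least $-C_R\tau$. If $x$ is regular, apply Lemma 4 in $P_x$ with radius $3R$. For each relevant non-bond distance $r=|x-y|$, it gives
$$|r-[r]|\le C_R\Big(\omega+\sum_{b\subset B(x,4R)}|\sigma_b|\Big).$$
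In either case,
$$\mathcal E_x(U_x)\ge\beta_x-C_R\tau\Big(\omega+\sum_{b\subset B(x,4R)}|\sigma_b|+\mathbf 1_{x\text{ irregular}}\Big).\tag{14}$$

*Step 2: deep atoms.* Every atom contributing to $\mathcal E_x(U_x)$ is $u_x(k)$ for some $k\in L$ with $|k|\le3\rho(x)\le d(x)/30$. We compare the two sums in $\mathcal E_x(U_x)$ term by term. The bonds contribute at least $\beta_x$, by (2).

For a long pair $(0,k)$, put $r=|k|$ and $r'=|u_x(k)-x|$. If $r\le4R$, then (10) gives $|r'-r|\le C_R\delta$. If $r>4R$, then $r'>3R$. In both cases $V_0(r')=V_0(r)$ and $r'\ge\max(\frac43,r/1.1)$. Taylor's formula gives
$$U_x(r')-U_x(r)\ge V_x'(r)(r'-r)-C\tau r^{-8}(r'-r)^2.$$
By Lemma 8,
$$U_x(r')-U_x(r)\ge V_x'(r)\sum_bc(0,k;b)\,\sigma_{u_x(b)}-C\tau r^{-7}S(x,9r).\tag{15}$$
We have $\sum_xS(x,9r)\le Cr^3S$ and $\sum_{k\in L\setminus0}|k|^{-4}\le C$. So the error terms in (15) total at most $C\tau S$.

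*Step 3: cancellation of the linear terms.* The total coefficient of $\sigma_b$ in the linear terms of all the $\beta_x$ and of (15) is
$$f_b=V'(\ell(b))+\frac12\sum_{\substack{x\text{ deep}\\ b\subset\Omega_x}}\ \sum_{(0,k)\text{ long}}V_x'(|k|)\,c(0,k;\Psi_xb).$$
Fix an endpoint $z=z_b$ of each bond. A nonzero term has $|k|\le2\rho(x)$. Hence $b$ and $y=u_x(k)$ lie in $B(x,0.03d(x))$, and $|d(z)-d(x)|\le0.03d(x)$.

If $d(z)\le200R$, there are at most $C_R$ nonzero terms, so $|f_b|\le C_R\tau$.

Suppose that $d(z)>200R$. Then $x$, $y$ and $b$ lie in $\Omega_x\cap\Omega_z$. By Lemma 7(3) and the invariance of $c$, the term equals
$$V_x'(|p-p'|)\,c(p,p';\Psi_zb),\qquad p=\Psi_zx,\quad p'=\Psi_zy.$$
Distinct terms give distinct ordered pairs $(p,p')$.

Conversely, take a long pair with $|p-p'|\le d(z)/200$ and $c(p,p';\Psi_zb)\ne0$. Then $x=u_z(p)$ and $y=u_z(p')$ are within $d(z)/100$ of $z$. So $x$ is deep, $y$ and $b$ lie in $\Omega_x$, and $\rho(x)\ge|p-p'|$. This pair therefore occurs in $f_b$, and $V_x'=V'$ at its length.

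Thus $f_b$ differs from the left side of (5) only in terms of length greater than $d(z)/200$. By (5) and (6),
$$|f_b|\le C\tau'd(z_b)^{-3}.$$

*Step 4: summation.* Steps 1–3 give
$$\begin{aligned}\sum_x\mathcal E_x(U_x)\ge{}&(\tfrac14-C\tau)S-C_R\tau\omega N_B-C_R\tau N_I\\&-C_R\tau\sum_{d(z_b)\le200R}|\sigma_b|-C\tau'\sum_{d(z_b)>200R}d(z_b)^{-3}|\sigma_b|.\end{aligned}$$
The first sum has at most $C_RN_B$ terms. For each of them, with a larger constant on the right,
$$C_R\tau|\sigma_b|\le\tfrac1{16}\sigma_b^2+C_R\tau\omega.$$
This follows from Young's inequality if $\omega=\tau$, and from $|\sigma_b|\le2\delta$ if $\omega=\delta$.

Each term from the second sum is at most $\frac1{16}\sigma_b^2+C\tau'^2d(z_b)^{-6}$. By (9), these values $d(z_b)^{-6}$ sum to at most $CN_B$. The lemma follows. ∎

### The tail

Simply discarding an $r^{-6}$ tail would cost a logarithm. We compare densities instead.

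**Lemma 11.** *With an absolute constant $C$,*
$$\sum_x|\mathcal E_x(V-V_x)|\le C\tau'\,(S+N_B/R).$$

*Proof.* Let $\varrho$ be the density of $L$. Let $W_y$ be the Voronoi cell of $y\in X$ intersected with $\overline B(y,1)$. These sets partition $M$ up to null sets. Put $a_y=\big|1-\varrho|W_y|\big|\le C$.

If $d(y)\ge1000$, then $W_y$ is cut out of the unit ball by the planes bisecting $y$ and $u_y(k)$, for $0<|k|\le3$. The same construction in $L$ gives volume $1/\varrho$. Moving these boundedly many points by at most $s$ changes the volume by at most $Cs$. So (10) gives $a_y^2\le C\,S(y,27)$. With (9), this yields
$$\sum_ya_y^2\le C(S+N_B).\tag{16}$$

For $t\ge R$ put $D_x(t)=\#(X\cap B(x,t))-\#(L\cap B(0,t))$. We have
$$\sum_{y\in B(x,t)}|W_y|=|M\cap B(x,t)|+O(t^2),\qquad\#(L\cap B(0,t))=\varrho|B(0,t)|+O(t^2).$$
Using $a_y\le t^{-1}+ta_y^2$, we obtain
$$|D_x(t)|\le Ct^2+C|B(x,t)\setminus M|+t\sum_{y\in B(x,t)}a_y^2.\tag{17}$$

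The balls $B(x,\frac14)$ are disjoint and lie in $M$. Also $|(M+\xi)\setminus M|\le|\xi|\operatorname{Per}(M)$ for every vector $\xi$. Hence, by (8),
$$\sum_x|B(x,t)\setminus M|\le C\int_M|B(p,2t)\setminus M|\,dp=C\int_{|\xi|<2t}|(M+\xi)\setminus M|\,d\xi\le Ct^4N_I.$$
Combining this with (9), (16) and (17) gives
$$\sum_{x:\,d(x)\le100t}|D_x(t)|\le C(t^5N_B+t^4S).$$

Finally,
$$\mathcal E_x(V-V_x)=-\frac12\int_{\rho(x)}^\infty(V-V_x)'(t)\,D_x(t)\,dt,$$
and $|(V-V_x)'(t)|\le C\tau't^{-7}$. The condition $t\ge\rho(x)$ means that $t\ge R$ and $d(x)\le100t$. The sum in the lemma is therefore at most
$$C\tau'\int_R^\infty(t^{-2}N_B+t^{-3}S)\,dt.\qquad∎$$

## 6. Proof of Theorem 2

Let $X$ first be separated as in §§4–5. Inserting Lemmas 9–11 into (12) gives
$$E(X)-e_*\#X\ge\tfrac12N_D+\tfrac12\gamma N_F+(\tfrac18-C\tau')S-C_R\varepsilon N_I-\theta N_B,$$
where, by (H3),
$$\theta=C\tau'/R+C_R\tau\omega+C\tau'^2\le(CK/R+C_R\varepsilon+CK\varepsilon)\,\gamma.$$
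Choose $R$, and then $\varepsilon$, so that $\theta\le\gamma/4$. Since $\gamma\le C\varepsilon$, (7) lets us absorb all negative multiples of $N_I$ into $\frac14N_D$. Thus
$$E(X)-e_*\#X\ge C_R^{-1}N_I+\tfrac14\gamma N_F+\tfrac1{16}S.$$

For an arbitrary finite $X$, Lemma 6 now gives
$$E(X)-e_*\#X\ \ge\ \#(X\setminus X')+C_R^{-1}N_I+\tfrac14\gamma N_F+\tfrac1{16}S,\tag{18}$$
where $N_I$, $N_F$ and $S$ refer to $X'$.

**(a)** The lower bound follows from (18) and (8). For the upper bound, take $N$ sites of $L$ nearest the origin. A site at depth $s$ in this ball misses interactions of total size at most $C(1+s)^{-3}$. These errors sum to $O(N^{2/3})$.

**(b)** Fix $r\ge2$ and $\eta'>0$. By (10), an atom $x\in X'$ is $(r,\eta')$-perfect in $X$ provided that:

* no atom of $X\setminus X'$ lies in $B(x,r)$;
* $d(x)\ge1000+60r$;
* $Cr\,S(x,18r)\le\eta'^2$.

The number of remaining atoms is at most a constant, depending on $r$ and $\eta'$, times $\#(X\setminus X')+N_B+S$. Now apply (18).

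**(c)** Let $Y$ be periodic with finite energy per particle $e_Y$, and put $Y_t=Y\cap B(0,t)$. Then $E(Y_t)/\#Y_t\to e_Y$, so $e_Y\ge e_*$.

If equality holds, then (b) shows that, for any $r$ and $\eta'$, only $o(t^3)$ atoms of $Y_t$ fail to be $(r,\eta')$-perfect. Every translation class of $Y$ has positive density. So every atom $y$ of $Y$ is perfect for all $r$ and $\eta'$. Compactness of $O(3)$ gives $Y=y+QL$. ∎

## 7. Proof of Theorem 1

Put $\Delta=V(\sqrt{8/3})-3V(\sqrt3)$. All other distances occurring in the couplings $J_j$ exceed $15/8$. Hence
$$J_2=\Delta+O(\|V\|_{15/8}),\qquad\gamma=|\Delta|+O(\|V\|_{15/8}).\tag{19}$$
The three named potentials decrease to $V(1)=-1$ and then increase. For them we take $\delta=\varepsilon$.

### Lennard-Jones potentials

Take $K=1$. We have
$$V(r)=-r^{-m}\Big(1+m\int_1^rs^{m-n-1}\,ds\Big).$$
Therefore
$$V\ge r^{-m}\big(m\log(1/r)-1\big)\quad(r\le1),\qquad r^{-m}\le-V\le r^{-m}(1+m\log r)\quad(r\ge1).$$
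Also
$$rV'=-m(V+r^{-n}),\qquad r^2V''=-(m+1)rV'+mn\,r^{-n}.$$
For $r\ge\frac43$ and $m\ge4$ we have $nr^{-n}\le mr^{-m}$. Hence, for large $m$ and uniformly in $n>m$,
$$\|V\|_a\le Cm^3a^{-m}\qquad(\tfrac43\le a\le2).$$

These bounds give (H1) for large $m$. By (19) they also give $J_2<0$ and $\gamma\ge\frac12(3/8)^{m/2}$. On the other hand,
$$\tau'\le Cm^32^{-m},\qquad\tau^2\le Cm^6(9/16)^m.$$
Since $\frac12<\frac9{16}<\sqrt{3/8}$, (H3) follows.

For (H2), use the identity
$$r^2V''=-(n+m+1)rV'-nmV.$$
Where $V<-\frac14$ and $|V'|\le2$, we have $r<2$, and the right side is at least $n(m/4-12)$. This exceeds 2 for large $m$.

### Morse potentials

Take $K=1$. For large $a$,
$$\|V\|_s\le Ca^2e^{-a(s-1)}\qquad(\tfrac43\le s\le2),$$
and (H1) holds. The identity $V''=-3aV'-2a^2V$ gives (H2).

By (19), $J_2<0$ and $\gamma\ge e^{-a(\sqrt{8/3}-1)}$. We have $\tau'\le Ca^2e^{-a}$ and $\tau^2\le Ca^4e^{-2a/3}$. Since $\sqrt{8/3}-1<\frac23$, (H3) follows.

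### Kihara potentials

We first show that, for every $p\ge6$, the function $r^{-p}$ has all $J_j>0$ and $\gamma>0$. We compare layers through Gaussians, as in [BP]. Poisson summation gives
$$\Theta(s):=\sum_{t\in T}\big(e^{-s|t|^2}-e^{-s|t+v|^2}\big)=\frac{2\pi}{\sqrt3\,s}\sum_{\xi\in T^*}(1-\cos2\pi\xi\cdot v)\,e^{-\pi^2|\xi|^2/s}.$$
So $F(s)=s^{p/2-2}\Theta(s)/\Gamma(p/2)$ is positive and increasing. Writing $r^{-p}$ as a mixture of Gaussians gives
$$J_j=\int_0^\infty F(s)\,s\,e^{-2sj^2/3}\,ds>0,\qquad\gamma=\int_0^\infty F(s)\,sH(s)\,ds,$$
where
$$H(s)=e^{-8s/3}-\sum_{j\ge3}(j-1)e^{-2sj^2/3}.$$
The function $e^{8s/3}H(s)$ increases from $-\infty$ to 1. So $H$ changes sign once, from negative to positive, at some $s_0$. Consequently
$$\gamma\ge F(s_0)\int_0^\infty sH(s)\,ds=\tfrac94F(s_0)\Big(\tfrac18-\zeta(3)+\zeta(4)\Big)>0,$$
because $\zeta(3)-\zeta(4)<1.203-1.082<\frac18$.

It follows that
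$$W(r)=-(r-1)^{-6}=-\sum_{p\ge6}\binom{p-1}5r^{-p}$$
has $J_2(W)<0$ and $\gamma(W)>0$.

As $a\to1$, the function $V/(2(1-a)^6)$ converges to $W$ in $\|\cdot\|_{4/3}$. Both $J_2$ and $\gamma$ are continuous in this norm. Hence $J_2(V)<0$ and $\tau'\le\tau\le K\gamma(V)$ for a fixed $K$, while $\tau\to0$. This gives (H3), and (H1) is immediate.

For (H2), write $V(r)=\Phi(s)$ with $\Phi(s)=s^{-12}-2s^{-6}$ and $s=\frac{r-a}{1-a}$. As $a\to1$, the conditions $\Phi(s)<-\frac14$ and $|\Phi'(s)|\le2(1-a)$ force $s\to1$. Since $\Phi''(1)=72$, (H2) holds.

### Flatley–Theil potentials

We use the following conditions from [FT, Definition 2.1]. The potential is continuous, $V(1)=-1$, and $V(r)\to0$ at infinity. The sum $\sum_{k\in\mathrm{fcc}\setminus0}V(r|k|)$ is minimal at $r=1$. Moreover $\Delta\ge\alpha^{1/2}$, and
$$V\ge1/\alpha\ \text{ on }(0,1-\alpha],\qquad V''\ge1\ \text{ on }(1-\alpha,1+\alpha),$$
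$$|V''|\le\alpha^{1/4}\ \text{ on }(1+\alpha,\sqrt{7/2}],\qquad|V''|\le\alpha r^{-10}\ \text{ on }[\sqrt{7/2},\infty).$$
We allow a corner at $1+\alpha$, which these inequalities in fact force. Their additional condition $V'(\sqrt3)\ge0$ is not needed.

Integration from infinity gives $|V|+|V'|\le C\alpha^{1/4}$ beyond $1+\alpha$. Stationarity at $r=1$ gives $V'(1)=O(\alpha^{1/4})$. By convexity, $\min V=V(r_0)=-1+O(\alpha)$ for some $r_0$ with $|r_0-1|<\alpha$.

For small $\alpha$, the rescaled potential $\tilde V(r)=V(r_0r)/|V(r_0)|$ satisfies (H1) and (H2) with $\delta=3\alpha$. It has
$$\tau\le C\alpha^{1/4},\qquad\|\tilde V\|_{15/8}\le C\alpha,\qquad\Delta(\tilde V)\ge\alpha^{1/2}-C\alpha.$$
By (19), $J_2>0$ and $\gamma\ge\frac12\alpha^{1/2}$. Since $\tau\omega\le C\alpha^{5/4}$, (H3) holds with $K=1$.

Thus $V$ crystallizes into a dilated fcc. The normalization and property (c) show that the dilation factor is 1. ∎
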